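\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}

\def\vol{{\rm vol}}
\def\hvol{\widehat{\rm vol}}
\def\lct{{\rm lct}}
\def\mld{{\rm mld}}
\def\mult{{\rm mult}}
\def\ord{{\rm ord}}
\def\dv{{\rm div}}
\def\Spec{{\rm Spec}\,}
\def\Proj{{\rm Proj}\,}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\OO{{\mathcal O}}
\def\JJ{{\mathcal J}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fq{{\mathfrak q}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[On multiplicities of klt singularities]{On multiplicities of klt singularities with given local volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

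\begin{document}
\begin{abstract}
We prove that an $n$-dimensional klt singularity of local volume $\theta n^n$ has multiplicity at most $\theta^{1-n}$, and that its maximal ideal has log canonical threshold at least $n\theta$. We also show that the vertex of a K-semistable Fano cone of this volume is cut out set-theoretically by functions of degree at most $1/\theta$, whatever the dimension. All three bounds are sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
The local volume of a Kawamata log terminal (klt) singularity was introduced by Chi Li \cite{Li}. It is important for two reasons. It controls the singularities of K-semistable Fano varieties \cite{Liu}. It also singles out a degeneration of every klt singularity to a K-semistable Fano cone \cite{LX18,XZ25}, which is the first step in the algebraic construction of the metric tangent cones of \cite{DS}. In dimension $n$ the local volume is at most $n^n$, and its ratio $\theta$ to $n^n$ is called the volume density. A quotient $\CC^n/G$ by a finite group without reflections has $\theta=1/|G|$, so one may think of $1/\theta$ as a substitute for the order of the group.

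\medskip
A basic problem is to determine how complicated a singularity of given density can be, see \cite{LLX,HLQ,Zh}. Xu and Zhuang \cite{XZ24} proved that K-semistable Fano cones of fixed dimension with $\theta$ bounded from below form a bounded family. Hence the multiplicity is bounded by some function of $n$ and $\theta$. Their proof relies on Birkar's boundedness theorems and does not say what this function is. A sharp answer is known for minimal log discrepancies: settling \cite[Question 6.16]{LLX}, Han \cite{Han} recently proved that $\mld\geq n\theta$.

\medskip
Our main theorem gives the sharp bounds for the multiplicity and for the log canonical threshold of the maximal ideal.

\smallskip
\noindent
{\bf Theorem \ref{main}.}
Let $x\in (X,\Delta)$ be a klt singularity of dimension $n\geq 2$ and volume density $\theta$. Then
$$
\mult_xX\leq \theta^{1-n}
\qquad{\rm and}\qquad
\lct(X,\Delta;\fm_x)\geq n\theta .
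$$

\medskip
Both inequalities are equalities for the quotient singularities of type $\frac 1r(1,\ldots,1)$, for all $n$ and $r$. The second one strengthens Han's inequality, since $\mld_x(X,\Delta)\geq \lct(X,\Delta;\fm_x)$.

\medskip
For $\CC^n/G$ these bounds come from the fact that invariants of degree at most $|G|$ have no common zeros besides the origin. Such invariants are obtained by multiplying a linear form over an orbit. In general there is no group and there are no linear forms, but the conclusion still holds. Below, degrees are normalized so that the coordinates on $\CC^n$ have degree one.

\smallskip
\noindent
{\bf Theorem \ref{cones}.}
Let $(Y,\Delta,\xi)$ be a K-semistable log Fano cone of dimension $n\geq 2$, with volume density $\theta$ at the vertex $o$. For every point $p\neq o$ there is a homogeneous function of positive degree at most $\theta(p)/\theta\leq 1/\theta$ which does not vanish at $p$. The coordinate ring of $Y$ is generated in degrees at most $\max\{1/\theta,\,n/\theta-n\}$.

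\medskip
The proofs combine two ideas. The first is that the vertex of a cone is easily made into an isolated non-klt point. Suppose that an inhomogeneous function is very singular at $p$, while its lowest degree term is only mildly singular. Then vanishing of cohomology yields a function that separates $p$ from the vertex. Its degree is controlled by the \emph{difference} between the highest and the lowest degrees of the original function, and the degrees themselves cancel out. The second idea is to construct the inhomogeneous function as a product. We take a basis of the functions in a short range of degrees and correct each member by terms of higher degree, so that it vanishes to high order at $p$. Linear algebra bounds the average length of the corrections, and K-semistability says that the product of the basis is mildly singular.

\medskip
The same argument gives an effective base point freeness statement, which applies in particular to K\"ahler-Einstein Fano manifolds.

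\smallskip
\noindent
{\bf Corollary \ref{global}.}
Let $(S,\Delta_S)$ be a K-semistable log Fano pair of dimension $d\geq 1$ and volume $V$. Let $L$ be an integral Weil divisor with $-(K_S+\Delta_S)\sim_\QQ aL$ for some $a>0$. Then for every $s\in S$ there is a positive integer $j\leq (d+1)^d/V$ and a member of $|jL|$ that does not pass through $s$. In particular, if $V>\frac 12(d+1)^d$, then $L$ is Cartier and base point free.

\medskip
Here is the plan of the paper. Section \ref{sec.term} fixes the terminology and states the known results that we use. Section \ref{seclift} develops the first idea above, and Section \ref{secconstr} develops the second. The statements of this introduction are deduced in Section \ref{secmain}. Section \ref{seccomm} contains one more consequence and some questions that we leave open.

\section{Terminology}\label{sec.term}
This section collects definitions and known facts. We work over $\CC$, boundaries are effective $\QQ$-divisors, points are closed, and $n\geq 2$.

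\begin{definition}
Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity. For a real valuation $v$ centered at $x$ we denote its log discrepancy by $A(v)$ and put
$$
\vol(v)=\lim_{N\to\infty}\frac{\dim \OO_{X,x}/\{f: v(f)\geq N\}}{N^n/n!},
\qquad \hvol(v)=A(v)^n\vol(v).
$$
The local volume $\hvol(x)$ is the infimum of $\hvol(v)$ over such $v$ with $A(v)<\infty$. The volume density is $\theta(x)=\hvol(x)/n^n$.
\end{definition}

One always has $0<\theta(x)\leq 1$, by \cite{Li} and \cite[Appendix A]{LiuXu}.

\begin{definition}
A Koll\'ar component over $x$ is a prime divisor $S$ on a normal variety $X'$ with a projective birational morphism $X'\to X$, such that $S$ is the fiber over $x$, the morphism is an isomorphism away from $S$, the divisor $-S$ is $\QQ$-Cartier and relatively ample, and $(X',S+\Delta')$ is plt. Here $\Delta'$ is the strict transform of $\Delta$.
\end{definition}

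For a Koll\'ar component we put $a=A(\ord_S)$ and $L=-S\vert_S$. Adjunction gives a klt pair $(S,\Delta_S)$, and
\begin{equation}\label{kvol}
-(K_S+\Delta_S)\sim_\QQ aL,\qquad \hvol(\ord_S)=a^nL^{n-1},
\end{equation}
see \cite{LX20} or \cite[Lemma 2.8]{Han}. We write $\delta(S,\Delta_S)$ for the stability threshold of a log Fano pair \cite{FO,BJ}. The pair is K-semistable if and only if $\delta(S,\Delta_S)\geq 1$.

\begin{definition}\label{defcone}
A klt cone is a klt pair $(Y,\Delta)$, where $Y=\Spec R$ for a finitely generated graded domain $R=\bigoplus_{j\geq 0}R_j$ with $R_0=\CC$ and $R_j\neq 0$ for all $j\gg 0$, and $\Delta$ is $\CC^*$-invariant. We denote the vertex by $o$.
\end{definition}

We use the standard dictionary for cones, see \cite{Kol} and \cite[Section 2]{LX20}. The lowest degree of a function defines a valuation of $R$. It comes from a Koll\'ar component $S\cong\Proj R$, and we call $(S,\Delta_S)$ the base of the cone. One can choose the $\QQ$-divisor $L$ so that $R_j=H^0(S,\lfloor jL\rfloor)$. A nonzero $f\in R_j$ then defines an effective $\QQ$-divisor $D_f\sim_\QQ jL$ on $S$, with $D_{ff'}=D_f+D_{f'}$. For rational $c>0$, the pair $(Y,\Delta+c\,\dv f)$ is klt if and only if $(S,\Delta_S+cD_f)$ is klt and $cj<a$.

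\smallskip
If $S$ is a Koll\'ar component over an arbitrary klt singularity, then the associated graded ring of $\ord_S$ defines a klt cone with the same $(S,\Delta_S)$, $L$ and $a$, see \cite[Section 2]{LX20}.

\smallskip
The next statement expresses $\delta$ through the basis type divisors of Fujita and Odaka \cite{FO}. It is due to Blum and Jonsson \cite[Theorem A]{BJ}; see \cite{Xu} for the case of pairs.

\begin{theorem}\label{bj}
Let $(Y,\Delta)$ be a klt cone, let $\ell L$ be Cartier, and let $0<\tau<a\,\delta(S,\Delta_S)$. Then for every sufficiently large multiple $j$ of $\ell$ and every basis $f_1,\ldots,f_r$ of $R_j$, the pair
$(S,\Delta_S+\frac{\tau}{jr}\sum_iD_{f_i})$ is klt.
\end{theorem}

\begin{definition}
A log Fano cone $(Y,\Delta,\xi)$ is an affine klt pair with an effective action of a torus $T$, together with a real cocharacter $\xi$ of $T$. In the weight decomposition $R=\bigoplus_\chi R_\chi$ of the coordinate ring we require $R_0=\CC$, and $\langle\chi,\xi\rangle>0$ whenever $\chi\neq0$ and $R_\chi\neq 0$. The lowest $\xi$-weight defines a valuation centered at the vertex, whose log discrepancy $A(\xi)$ is linear in $\xi$. The cone is K-semistable if this valuation computes $\hvol(o)$. A homogeneous function is an element of some $R_\chi$, and its degree is $n\langle\chi,\xi\rangle/A(\xi)$.
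\end{definition}

This agrees with the usual notion of K-semistability by \cite{LX18}. Every rational $\eta$ close to $\xi$, rescaled to be primitive, makes $(Y,\Delta)$ a klt cone. The following approximation result is due to Xu and Zhuang. We quote it from \cite[Proposition 3.2 and Lemma 3.1]{Han}, and we apply it in the same way as that paper does.

\begin{theorem}\label{approx}
Let $0<\varepsilon<1$.
\begin{itemize}
\item Every klt singularity has a Koll\'ar component with $\delta(S,\Delta_S)\geq 1-\varepsilon$.
\item If $(Y,\Delta,\xi)$ is a K-semistable log Fano cone, then for all rational $\eta$ sufficiently close to $\xi$, the base of the corresponding klt cone has $\delta(S,\Delta_S)\geq1-\varepsilon$.
\end{itemize}
\end{theorem}

The example to keep in mind is the following.

\begin{example}\label{veronese}
Let $Y$ be the quotient of $\CC^n$ by the scalar action of the $r$-th roots of unity. It is a K-semistable cone with $S={\mathbb P}^{n-1}$, $L=\OO(r)$ and $a=n/r$. Thus $\theta=1/r$ by \eqref{kvol}. The vertex has multiplicity $r^{n-1}$, its maximal ideal has log canonical threshold $n/r$, and nonconstant homogeneous functions have normalized degree at least $r$.
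\end{example}

\section{Separating a point of a klt cone from the vertex}\label{seclift}
In this section and the next, $(Y,\Delta)$ is an $n$-dimensional klt cone, and degrees refer to the integer grading of Definition \ref{defcone}. For a point $p\neq o$ we denote by $j(p)$ the smallest $j>0$ such that some element of $R_j$ does not vanish at $p$. Our goal is to bound this number.

\begin{definition}
Let $F\in R$ be nonzero. Its initial term is its nonzero homogeneous component of lowest degree. Its width $w(F)$ is the difference between the highest and the lowest degrees of its nonzero components.
\end{definition}

Since $R$ is a domain, initial terms are multiplicative and $w(FF')=w(F)+w(F')$. The following proposition is a variant of the Koll\'ar-Shokurov connectedness argument.

\begin{proposition}\label{lift}
Let $F\in R$ have initial term $f$, and let $c>0$ be rational. Suppose that $(Y,\Delta+c\,\dv f)$ is klt and that $(Y,\Delta+c\,\dv F)$ is not klt at a point $p\neq o$. Then $j(p)\leq c\,w(F)$.
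\end{proposition}

\begin{proof}
Write $F=\sum_{j=d_0}^{d_1}F_j$ with $F_j\in R_j$, $F_{d_0}=f$ and $F_{d_1}\neq 0$. The assumption on $f$ gives $cd_0<a$. The family $\sum_jt^{j-d_0}F_j$ equals $f$ at $t=0$, and for $t\neq 0$ it is a scalar multiple of a $\CC^*$-translate of $F$. By lower semicontinuity of the log canonical threshold, $(Y,\Delta+c\,\dv F)$ is klt in a neighborhood of $o$.

\smallskip
Consider the compactification $\bar Y=\Proj R[z]$ with $\deg z=1$. The divisor at infinity $H=\{z=0\}$ is prime, $\QQ$-Cartier and ample. The order of the pole of an element of $R$ along $H$ is its highest degree, so
\begin{equation}\label{sections}
H^0(\bar Y,\OO(kH))=R_0\oplus\cdots\oplus R_k.
\end{equation}
We use bars for closures of divisors in $\bar Y$, and we claim that
\begin{equation}\label{can}
K_{\bar Y}+\bar\Delta\sim_\QQ-(a+1)H.
\end{equation}
Indeed, for divisible $b$ the graded module of sections of $b(K_Y+\Delta)$ is free, with a homogeneous generator $\omega$. An open subset of $Y$ is the product of an open subset of $S$ and $\CC^*$, with a coordinate $t$ of degree one on the second factor. Since the divisor $t=0$ has log discrepancy $a$, the form $\omega$ is the product of $t^{ab}(dt/t)^{b}$ and a rational pluricanonical form on $S$. It therefore has a pole of order $b(a+1)$ along $t=\infty$, which proves \eqref{can}.

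\smallskip
Pick $\ell$ such that $o$ is the only common zero of the elements of $R_\ell$. For large $s$ and general $g_1,\ldots,g_s\in R_\ell$, put
$$
B=\bar\Delta+c\,\overline{\dv F}+\frac{a-cd_0}{s\ell}\sum_{i=1}^s\overline{\dv g_i}.
$$
The log discrepancy of $S$ with respect to $(\bar Y,B)$ is $a-cd_0-(a-cd_0)=0$, so this pair is not klt at $o$. By Bertini's theorem it is klt in a punctured neighborhood of $o$. It is not klt at $p$. Moreover, \eqref{can} gives
$$
K_{\bar Y}+B\sim_\QQ\big(-a-1+cd_1+a-cd_0\big)H=\big(c\,w(F)-1\big)H.
$$
Hence $kH-(K_{\bar Y}+B)$ is ample for $k=\lfloor c\,w(F)\rfloor$.

\smallskip
Let $\pi:W\to\bar Y$ be a log resolution of $(\bar Y,B+H)$. Write $K_W+B_W=\pi^*(K_{\bar Y}+B)$ and put
$$
\JJ=\pi_*\OO_W(\lceil k\pi^*H-B_W\rceil).
$$
Kawamata-Viehweg vanishing on $W$ and the Leray spectral sequence give $H^1(\bar Y,\JJ)=0$. Since $B$ is effective, $\JJ$ is a subsheaf of $\OO(kH)$. Its restriction to $Y$ is the multiplier ideal of $(Y,B\vert_Y)$, whose zero set is the non-klt locus.

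\smallskip
Thus $o$ is an isolated point of the support of $\OO(kH)/\JJ$. This quotient has a global section which equals $1$ at $o$ and has zero germ at all other points. We lift it to $h\in H^0(\bar Y,\OO(kH))$, so that $h(o)=1$ and $h(p)=0$. By \eqref{sections} we have $h=1+h_1+\cdots+h_k$ with $h_j\in R_j$, and one of the $h_j$ does not vanish at $p$.
\end{proof}

\section{Singular functions of small width}\label{secconstr}
We now construct functions to which Proposition \ref{lift} applies. We fix a positive integer $e$ and consider the spaces
$$
U_m=R_m\oplus\cdots\oplus R_{m+e-1}.
$$
The first step is to extend Theorem \ref{bj} to them.

\begin{lemma}\label{window}
As $m\to\infty$, we have $\dim U_m\sim eL^{n-1}m^{n-1}/(n-1)!$. Let $\tau$ be a rational number with $0<\tau<a\min\{1,\delta(S,\Delta_S)\}$, and put
$$
c_m=\frac{\tau}{(m+e)\dim U_m}.
$$
Then for $m\gg0$ and every homogeneous basis of $U_m$ with product $f$, the pair $(Y,\Delta+c_m\dv f)$ is klt.
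\end{lemma}

\begin{proof}
Put $r_j=\dim R_j$ and pick $\ell$ with $\ell L$ Cartier. Fix finitely many nonzero homogeneous elements of $R$ whose degrees represent all residues modulo $\ell$. For large $j$, multiplication by suitable ones gives injections $R_{j''}\to R_j\to R_{j'}$, where $j'$ and $j''$ are multiples of $\ell$ at bounded distance from $j$. Therefore $r_j\sim L^{n-1}j^{n-1}/(n-1)!$, which gives the first claim.

\smallskip
Pick $\tau'$ with $\tau<\tau'<a\,\delta(S,\Delta_S)$, and let $f_j$ be the product of a basis of $R_j$. The image of this basis in $R_{j'}$ extends to a basis of $R_{j'}$, whose product is divisible by $f_j$. For large $j$ we have $\tau/(jr_j)\leq\tau'/(j'r_{j'})$. So Theorem \ref{bj} shows that for $m\gg0$ and $m\leq j<m+e$ the pair
$$
\Big(S,\Delta_S+\frac{\tau}{(m+e)r_j}D_{f_j}\Big)
$$
is klt. We take the convex combination of these pairs with weights $r_j/\dim U_m$ and see that $(S,\Delta_S+c_mD_f)$ is klt. Since $c_m\deg f<\tau<a$, the pair on the cone is klt as well.
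\end{proof}

\smallskip
The dimension count in the next lemma is the one used to define the controllability indices of a linear system, see \cite{Bru}.

\begin{lemma}\label{count}
Let $\fq\subset R$ be an ideal of finite colength, and let $g\in R_e$ be invertible modulo $\fq$. Put $r=\dim U_m$. Then there exist $F_1,\ldots,F_r\in\fq$ whose initial terms form a basis of $U_m$, such that
$$
\sum_{i=1}^rw(F_i)\leq e\,(\dim R/\fq+r).
$$
\end{lemma}

\begin{proof}
Write $U=U_m$. For $k\geq 0$ let $V_k$ be the image of $U+gU+\cdots+g^kU$ in $R/\fq$, and put $V_{-1}=0$. Let $B_k\subseteq U$ be the preimage of $gV_{k-1}$. The subspaces $B_k$ increase with $k$, and $U/B_k\cong V_k/gV_{k-1}$. Since $g$ is invertible modulo $\fq$, we get $\dim U/B_k=\dim V_k-\dim V_{k-1}$. Therefore
\begin{equation}\label{telescope}
\sum_{k\geq0}\dim U/B_k\leq\dim R/\fq,
\end{equation}
and in particular $B_k=U$ for large $k$.

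\smallskip
Any two filtrations of a finite-dimensional vector space have a common adapted basis. Let $u_1,\ldots,u_r$ be a basis of $U$ adapted both to the $B_k$ and to the filtration by lowest degree. The second condition means that the initial terms of the $u_i$ form a basis of $U$. Let $k_i$ be the smallest $k$ with $u_i\in B_k$. By the first condition, $\sum_ik_i$ equals the left hand side of \eqref{telescope}.

\smallskip
By the definition of $B_{k_i}$ there is an element
$$
F_i\in\fq\cap\big(u_i+gU+\cdots+g^{k_i}U\big).
$$
The terms added to $u_i$ have degree at least $m+e$, so $F_i$ has the same initial term as $u_i$. All degrees occurring in $F_i$ lie between $m$ and $m+e(k_i+1)$. Thus $w(F_i)\leq e(k_i+1)$, and we sum over $i$.
\end{proof}

\smallskip
We can now prove the estimate on which all of our results rest.

\begin{proposition}\label{key}
Let $(Y,\Delta)$ be an $n$-dimensional klt cone, and put $\delta=\min\{1,\delta(S,\Delta_S)\}$. Then every point $p\neq o$ satisfies
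$$
j(p)\leq\frac{\hvol(p)}{n\,(a\delta)^{n-1}L^{n-1}}.
$$
Equivalently, by \eqref{kvol},
\begin{equation}\label{keyeq}
\frac{n\,j(p)}{a}\leq\delta^{1-n}\,\frac{\hvol(p)}{\hvol(\ord_S)}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $e>0$ and $g\in R_e$ with $g(p)\neq0$. Also fix a valuation $v$ centered at $p$ with $A(v)<\infty$, and a rational number $\tau$ with $0<\tau<a\delta$. For large $m$ put
$$
r=\dim U_m,\qquad c=\frac{\tau}{(m+e)r},\qquad N=\frac{(m+e)A(v)}{\tau}.
$$
The ideal $\fq=\{h\in R:v(h)\geq N\}$ is primary to the maximal ideal of $p$, so $g$ is invertible modulo $\fq$. Let $F$ be the product of the functions $F_1,\ldots,F_r$ given by Lemma \ref{count}, and let $f$ be its initial term.

\smallskip
The function $f$ is the product of a homogeneous basis of $U_m$, so $(Y,\Delta+c\,\dv f)$ is klt by Lemma \ref{window}. On the other hand,
$$
c\,v(F)\geq crN=A(v),
$$
so $(Y,\Delta+c\,\dv F)$ is not klt at $p$. Proposition \ref{lift} and Lemma \ref{count} give
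\begin{equation}\label{finite}
j(p)\leq c\,w(F)\leq\frac{\tau e\,(\dim R/\fq+r)}{(m+e)\,r}.
\end{equation}
As $m\to\infty$, we have
$$
\dim R/\fq\sim\frac{\hvol(v)\,m^n}{n!\,\tau^n},\qquad
r\sim\frac{eL^{n-1}m^{n-1}}{(n-1)!}.
$$
So the right hand side of \eqref{finite} tends to $\hvol(v)/(n\tau^{n-1}L^{n-1})$, which no longer involves the auxiliary degree $e$. We conclude by letting $\tau\to a\delta$ and taking the infimum over $v$.
\end{proof}

\section{The main results}\label{secmain}
In this section we apply Proposition \ref{key} to arbitrary klt singularities, to K-semistable cones and to Fano varieties, in this order.

\begin{theorem}\label{main}
Let $x\in (X,\Delta)$ be a klt singularity of dimension $n\geq 2$ and volume density $\theta$. Then
$$
\mult_xX\leq \theta^{1-n}
\qquad{\rm and}\qquad
\lct(X,\Delta;\fm_x)\geq n\theta .
$$
\end{theorem}

\begin{proof}
Fix $0<\varepsilon<1$ and put $C=(1-\varepsilon)^{1-n}$. By Theorem \ref{approx} there is a Koll\'ar component $S\subset X'$ over $x$ with $\delta(S,\Delta_S)\geq1-\varepsilon$. Put
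$$
\theta_S=\frac{\hvol(\ord_S)}{n^n}=\frac{a^nL^{n-1}}{n^n}\geq\theta.
$$
We apply \eqref{keyeq} to the cone defined by the associated graded ring of $\ord_S$, using $\hvol(p)\leq n^n$. This gives finitely many homogeneous elements of positive degrees $j_i$ with no common zeros on $S$, such that
\begin{equation}\label{M}
M:=\max_ij_i\leq\frac{Ca}{n\theta_S}.
\end{equation}
We lift them to $h_i\in\fm_x$ with $\ord_S(h_i)=j_i$.

\smallskip
Let $\ell$ be a common multiple of the $j_i$ such that $\ell S$ is Cartier. Let $\fb$ be the ideal generated by the $h_i^{\ell/j_i}$, so that $\fb\subseteq\fm_x^{\ell/M}$. The generators of $\fb$ are sections of $\OO_{X'}(-\ell S)$ with no common zeros on $S$. After shrinking $X$ we thus have $\fb\,\OO_{X'}=\OO_{X'}(-\ell S)$. It follows that $\fb$ is $\fm_x$-primary, with Hilbert-Samuel multiplicity $\ell^nL^{n-1}$. Since $(X',S+\Delta')$ is plt, we also have $\lct(X,\Delta;\fb)=a/\ell$.

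\smallskip
Comparing $\fb$ with $\fm_x^{\ell/M}$ and using \eqref{M}, we obtain
$$
\mult_xX\leq M^nL^{n-1}\leq C^n\,\frac{a^nL^{n-1}}{n^n\theta_S^n}=C^n\theta_S^{1-n}\leq C^n\theta^{1-n}
$$
and
$$
\lct(X,\Delta;\fm_x)\geq\frac aM\geq\frac{n\theta_S}{C}\geq\frac{n\theta}{C}.
$$
Both claims follow as $\varepsilon\to0$.
\end{proof}

\smallskip
In the next theorem the vector $\xi$ may be irrational, and degrees are the normalized ones.

\begin{theorem}\label{cones}
Let $(Y,\Delta,\xi)$ be a K-semistable log Fano cone of dimension $n\geq 2$, with volume density $\theta$ at the vertex $o$. For every point $p\neq o$ there is a homogeneous function of positive degree at most $\theta(p)/\theta\leq 1/\theta$ which does not vanish at $p$. The coordinate ring of $Y$ is generated in degrees at most $\max\{1/\theta,\,n/\theta-n\}$.
\end{theorem}

\begin{proof}
Fix homogeneous generators $y_1,\ldots,y_s$ of $R$, of nonzero weights $\chi_i$. For $\eta$ near $\xi$ put $d_i(\eta)=n\langle\chi_i,\eta\rangle/A(\eta)$, and write $d_i=d_i(\xi)$. For rational $\eta$, the left hand side of \eqref{keyeq} for the corresponding klt cone is the minimum of $d_i(\eta)$ over all $i$ with $y_i(p)\neq0$. We have $\hvol(\ord_S)\geq\hvol(o)$. So by Theorem \ref{approx} this minimum is at most $(1-\varepsilon)^{1-n}\theta(p)/\theta$ when $\eta$ is close enough to $\xi$. Letting $\eta\to\xi$ and then $\varepsilon\to0$, we find $i$ with $y_i(p)\neq0$ and $d_i\leq\theta(p)/\theta$. This proves the first claim.

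\smallskip
Put $I=\{i:d_i\leq1/\theta\}$, and let $\fa$ be the ideal generated by the $y_i$ with $i\in I$. We have just seen that $\fa$ is $\fm_o$-primary. Hence $R$ is finite over the subalgebra $R'$ generated by these $y_i$. Let $v$ be a divisorial valuation centered at $o$, and put
$$
\kappa=\min_{i\in I}\frac{v(y_i)}{d_i}>0.
$$
We claim that for every homogeneous $f\in R$
\begin{equation}\label{three}
v(\fa)\leq\kappa/\theta,\qquad v(f)\geq\kappa\deg f,\qquad A(v)\geq n\kappa.
\end{equation}
The first inequality follows from the definition of $I$. The second is clear for $f\in R'$. It extends to all homogeneous $f$, because $f$ satisfies a homogeneous monic equation over $R'$.

\smallskip
For the third inequality, consider the klt cone given by a rational $\eta$ near $\xi$, and let $j_i$ be the integer degrees of the $y_i$. As in the proof of Theorem \ref{main}, for divisible $\ell$ the ideal generated by all the $y_i^{\ell/j_i}$ has log canonical threshold $a/\ell$. Hence
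$$
A(v)\geq a\min_i\frac{v(y_i)}{j_i}=n\min_i\frac{v(y_i)}{d_i(\eta)}.
$$
We let $\eta\to\xi$ and apply the second inequality of \eqref{three} to the $y_i$. This proves the claim.

\smallskip
Now let $f$ be homogeneous with $\deg f>n/\theta-n$. Then \eqref{three} gives $v(f)+A(v)>n\,v(\fa)$. This also holds for divisorial valuations with any other center on $Y$, since for them $v(\fa)=0$ and $A(v)>0$. So $f$ lies in the multiplier ideal $\JJ((Y,\Delta);\fa^n)$. Skoda's theorem for pairs \cite[Section 9.6]{Laz} states that in dimension $n$ this ideal equals $\fa\cdot\JJ((Y,\Delta);\fa^{n-1})$. Thus $f\in\fa$. If moreover $\deg f>1/\theta$, then $f\in\fa\,\fm_o\subseteq\fm_o^2$. Hence $\fm_o/\fm_o^2$ vanishes in degrees above $\max\{1/\theta,\,n/\theta-n\}$, which is the second claim.
\end{proof}

\begin{remark}
Example \ref{veronese} gives equality in both parts of Theorem \ref{main} and in the first claim of Theorem \ref{cones}. For a quotient $\CC^n/G$, the ratio $\theta(p)/\theta$ is the number of points in the orbit over $p$.
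\end{remark}

\begin{corollary}\label{global}
Let $(S,\Delta_S)$ be a K-semistable log Fano pair of dimension $d\geq 1$ and volume $V$. Let $L$ be an integral Weil divisor with $-(K_S+\Delta_S)\sim_\QQ aL$ for some $a>0$. Then for every $s\in S$ there is a positive integer $j\leq (d+1)^d/V$ and a member of $|jL|$ that does not pass through $s$. In particular, if $V>\frac 12(d+1)^d$, then $L$ is Cartier and base point free.
\end{corollary}

\begin{proof}
The spectrum of $\bigoplus_{j\geq 0}H^0(S,jL)$, with the cone over $\Delta_S$ as its boundary, is a klt cone of dimension $n=d+1$ with base $(S,\Delta_S)$, see \cite{Kol}. Let $p$ be a point over $s$. We have $\delta=1$, $a^dL^d=V$ and $\hvol(p)\leq n^n$. So Proposition \ref{key} gives $j(p)\leq(d+1)^d/V$.
\end{proof}

\section{Comments and questions}\label{seccomm}
We close with an application to hyperplane sections and with two points that our method does not settle.

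\medskip
Suppose that $\lct(X,\Delta;\fm_x)>1$, and let $H$ be a general hyperplane section through $x$. A log resolution of $\fm_x$ shows that $(X,\Delta+H;\fm_x^t)$ is plt whenever $t\geq 0$ and $1+t<\lct(X,\Delta;\fm_x)$. By adjunction, $H$ is klt with the induced boundary, and the threshold of the maximal ideal drops by at most one. Theorem \ref{main} thus implies that a klt singularity stays klt after being cut by $k$ general hyperplanes through $x$, for every $k<n\theta$. Example \ref{veronese} shows that this range cannot be enlarged.

\medskip
Noether's theorem \cite{Noe} says that the invariants of a finite group $G$ are generated in degrees at most $|G|$. It is natural to ask whether the coordinate ring of every K-semistable log Fano cone is generated in degrees at most $1/\theta$. We have not proved this. Theorem \ref{cones} shows that the ring is finite over the subalgebra generated in these degrees, and gives generation at the cost of a factor of at most $n$. This factor enters only through Skoda's theorem.

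\medskip
Han \cite{Han} proves that $\mld_x(X,\Delta)=n\theta$ holds only for the singularities of Example \ref{veronese}, with $\Delta=0$. We do not know whether these are also the only cases of equality in Theorem \ref{main}.

\end{document}
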